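\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\tr}{{\rm tr}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\Inc}{{\rm Inc}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}

\title[Polynomial Identities of $2\times2$ Matrices]{Crossingless Diagrams and the Polynomial Identities of $2\times 2$ Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an infinite field of characteristic two. We prove that the polynomial identities of $M_2(K)$ have a finite basis, and that those of degree at most ten suffice. A finite basis also exists for $M_2(\bZ)$, and for generic $2\times2$ matrices over any commutative Noetherian ring. The method is to treat the Cayley--Hamilton identity as a skein relation, resolve products of matrices and traces into crossingless diagrams, and carry the resulting relations back to the free algebra. As an application of the same calculus we show that the central polynomials of $M_2(K)$ are not finitely generated.
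\par\mbox{}\par\noindent {\em Keywords: polynomial identity, finite basis problem, trace identity, central polynomial, skein theory.}
\par\mbox{}\par\noindent {\em AMS Subject Classification:} 16R10, 16R30.
\end{abstract}

\maketitle

\section{Introduction}

The finite basis problem for an algebra asks whether all of its polynomial identities follow from finitely many. For $2\times2$ matrices in characteristic zero Razmyslov \cite{raz} answered yes in 1973. Drensky \cite{drensky} reduced his basis to two identities, and Kemer \cite{kemer} later obtained a finite basis for every associative algebra in that characteristic. Matrices over finite fields were treated in \cite{kruse}, \cite{lvov} and \cite{MK}, and Koshlukov \cite{kosh} found a basis over infinite fields of odd characteristic. To our knowledge the problem has remained open over infinite fields of characteristic two, and over $\bZ$; see \cite{ADKT} and \cite{kosh} for background. There were grounds for expecting a negative answer. Kemer's theorem fails in positive characteristic \cite{belov} \cite{grishin} \cite{shchigolev}, and Vaughan-Lee \cite{VL} showed that the {\em Lie} algebra of $2\times2$ matrices over an infinite field of characteristic two has no finite basis. We prove that the answer is positive in both remaining cases.

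The idea comes from Bullock's comparison of the Kauffman bracket skein module with the ring of $SL_2$ characters \cite{bullock}. He regards the fundamental trace identity as a rule for smoothing a crossing, so that calculations can be made in a basis of crossingless diagrams. He then builds a map $\Psi$ out of a ring of formal traces, shows that vanishing under $\Psi$ survives substitution, and is left with a short list of identities to check. We follow this plan with the free associative algebra as the target of $\Psi$. The difficulty is that a polynomial identity contains no traces. However, a trace can be absorbed by a triple commutator:
\[ \tr(U)\,[[Y,Z],W]=[\,U[Y,Z]+[Y,Z]U,\;W\,]. \]
Absorbing traces into an ideal is a device of Razmyslov \cite{raz} \cite{razbook}. This instance of it has no denominators, and the quotient by the ideal is small enough for the well-quasi-ordering method of Higman \cite{higman} and Cohen \cite{cohen}.

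Section 2 fixes notation and establishes the chain condition on that quotient. In Section 3 we resolve the ring of generic matrices with traces into crossingless diagrams, which gives a presentation by relations of degree at most four. (Its structure in characteristic zero is due to Procesi \cite{procesi}, and its identities in a language with traces and determinants to Zubkov \cite{zubkov}.) We deduce that the ideal of triple commutators is presented in bounded degree. Section 4 uses $\Psi$ to convert this presentation into a finite basis. In characteristic two the argument yields the degree bound ten. We do not claim that this is sharp, and over $\bZ$ we obtain no explicit bound.

The paper ends with central polynomials. Those of $2\times 2$ matrices are finitely generated in characteristic zero \cite{okhitin} and in odd characteristic \cite{CK}. By counting loops in diagrams we show that in characteristic two they are not.

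\section{Definitions and Background}

Let $\kk$ be a commutative Noetherian ring with unit. Let $F=\kk\langle x_1,x_2,\ldots\rangle$ be the free associative algebra and $F_+$ the ideal of polynomials without constant term. A {\em substitution} is an endomorphism of $F$ preserving $F_+$, and a {\em T-ideal} is an ideal stable under all substitutions. (Permitting constant terms in substitutions would only make finite generation easier.)

Consider the generic matrices
\[ X_i=\begin{pmatrix} a_i&b_i\\ c_i&d_i\end{pmatrix} \]
over the polynomial ring $\cO_\kk=\kk[a_i,b_i,c_i,d_i : i\ge1]$. Define $\Phi:F\rightarrow M_2(\cO_\kk)$ by $x_i\mapsto X_i$. Its image $R$ is the {\em ring of generic matrices}, and its kernel $\cM$ is a T-ideal. If $K$ is an infinite integral domain containing $\kk$, then $\cM$ is the set of identities of $M_2(K)$ with coefficients in $\kk$.

All of these objects are multigraded by the degrees in the separate indices. Let $\cM_N$ be the T-ideal generated by the elements of $\cM$ of total degree at most $N$. After its variables are renamed, a multihomogeneous element of degree at most $N$ involves only $x_1,\ldots,x_N$. Since $\kk$ is Noetherian, $\cM_N$ is a finitely generated T-ideal. Our goal is therefore to prove that $\cM=\cM_N$ for some $N$.

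We identify scalars with scalar matrices. The {\em trace ring} $T$ is the algebra generated by $R$ and the elements $t_i=\tr(X_i)$, and $T_+$ is its part of positive degree. The anti-automorphism $\overline Y=\tr(Y)-Y$ preserves $T$, so $T$ contains the traces of all its elements. The polarized Cayley--Hamilton identity reads
\begin{equation}\label{CH}
YZ+ZY=\tr(Y)Z+\tr(Z)Y-\tr(Y)\tr(Z)+\tr(YZ).
\end{equation}
Write $y\circ z=yz+zy$ and $[y,z,w]=[[y,z],w]$. Then
\begin{equation}\label{traceless}
Y\circ Z=\tr(Y)Z+\tr(YZ)\qquad\text{whenever }\tr(Z)=0,
\end{equation}
and consequently
\begin{equation}\label{absorb}
\tr(U)[Y,Z,W]=[U\circ[Y,Z],W].
\end{equation}

Let $\cI$ be the ideal of $F$ generated by all $[y,z,w]$, and let $I$ be the ideal of $T$ generated by $\Phi(\cI)$. Call $[y,z,w]$ {\em short} if $z$ and $w$ are letters and $y$ is a word of length one or two.

\begin{lemma}\label{short} {\rm (Compare \cite{latyshev}).}
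The short triple commutators generate $\cI$. A triple commutator of words can be reduced to short ones by substitution instances of three relations among triple commutators, each valid in $F$ and of degree at most five.
\end{lemma}

\begin{proof}
With the abbreviation $g(y)=[y,z,w]$, the relations are
\begin{align*}
[y,z,w_1w_2]&=[y,z,w_1]w_2+w_1[y,z,w_2],\\
[y,z_1z_2,w]&=[yz_1,z_2,w]+[z_2y,z_1,w],\\
g(y_1y_2y_3)&=g(y_1y_2)y_3+y_1g(y_2y_3)-y_1g(y_2)y_3\\
&\quad+y_2\bigl(g(y_1y_3)-g(y_1)y_3-y_1g(y_3)\bigr)\\
&\quad+[y_1,z,y_2][y_3,w]+[y_1,w,y_2][y_3,z].
\end{align*}
The first and third follow from the Leibniz rule, and they lower the degree of the triple commutators involved. The second is checked by expanding the inner brackets. It preserves the degree and shortens the middle entry.
\end{proof}

Both $F/\cI$ and $T/I$ are quotients of the polynomial extension
\[ B=(F/\cI)[t_1,t_2,\ldots]. \]
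The monoid $\Inc$ of strictly increasing maps of the positive integers acts on all of our rings by changing indices. By a {\em family of symbols} we mean a set $\{e(i_1,\ldots,i_r): i_1<\cdots<i_r\}$ with $r$ fixed. Each symbol is given a multidegree supported on its indices, compatibly with the action of $\Inc$.

\begin{lemma}\label{noeth} {\rm (Compare \cite{cohen}).}
In the free right $B$-module on finitely many families of symbols, every multigraded $\Inc$-stable submodule is generated by finitely many orbits. In particular it is generated in bounded degree.
\end{lemma}

\begin{proof}
Commutators are central in $B$. The identity
\[ [xy,z,u]=x[y,z,u]+[x,z,u]y+[x,u][y,z]+[x,z][y,u] \]
shows that a product $[x_{i_1},x_{i_2}]\cdots[x_{i_{2r-1}},x_{i_{2r}}]$ in $B$ is alternating in all of its indices. Filter $B$ by the powers of its commutator ideal. The associated graded ring is then a quotient of the commutative ring
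\[ E=\kk[x_i,t_i: i\geq 1]\otimes{\textstyle\bigwedge^{\rm even}}(\theta_1,\theta_2,\ldots). \]
The filtration is finite in each multidegree, so a strictly increasing chain of multigraded submodules remains strictly increasing on passing to associated graded modules. Hence it is enough to prove the lemma with $E$ in place of $B$.

Encode a monomial $e\,x^\alpha t^\beta\theta_S$ by the word whose $i$-th letter records $\alpha_i$, $\beta_i$, whether $i\in S$, and whether $i$ is an index of $e$. Compare letters by $\le$ in the first two coordinates and by equality in the last two. By Higman's lemma \cite{higman}, any infinite sequence of monomials has an infinite subsequence $\mu_1,\mu_2,\ldots$ with the following property: for $j<l$ we have $\mu_l=\pm\pi(\mu_j)\nu$ for some $\pi\in\Inc$ and some monomial $\nu$ of $E$.

Order monomials first by the family of $e$ and then lexicographically by their words. If $f$ has leading monomial $\mu$ and $\pi(\mu)\nu\ne0$, then $\pi(f)\nu$ has leading monomial $\pm\pi(\mu)\nu$. Suppose that some submodule is not generated by finitely many orbits. Choose multihomogeneous elements $f_1,f_2,\ldots$ of it, each outside the submodule generated by the orbits of its predecessors, and each with the least leading monomial among such elements of its multidegree. Pass to a subsequence as above. Since $\kk$ is Noetherian, some member $f_l$ has its leading coefficient in the ideal generated by those of earlier members. Subtracting a combination of elements $\pi(f_j)\nu$ lowers the leading monomial of $f_l$, which contradicts its choice.
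\end{proof}

\section{Trace Identities}

For $i<j$ put $q_{ij}=\tr(X_i\overline X_j)$. Identity (\ref{CH}) becomes a rule for reordering two matrices,
\begin{equation}\label{skein}
X_jX_i=-X_iX_j+t_iX_j+t_jX_i-q_{ij}.
\end{equation}
A {\em diagram} is a formal product
\[ X^\alpha t^\beta q^\gamma=X_1^{\alpha_1}X_2^{\alpha_2}\cdots\;\prod_i t_i^{\beta_i}\prod_{i<j}q_{ij}^{\gamma_{ij}}. \]
We picture the indices as points on a line and each factor $q_{ij}$ as an arc from $i$ to $j$, of {\em length} $j-i$. A {\em crossing} is a pair of arcs $q_{ik}q_{jl}$ with $i<j<k<l$. The next theorem plays the role that Przytycki's basis for the skein module of a handlebody plays in \cite{bullock}.

\begin{theorem}\label{basis}
The crossingless diagrams are a $\kk$-basis of $T$. With $q_{ij}$ defined by {\rm(\ref{skein})}, the algebra $T$ is presented by the generators $X_i$, $t_i$ and the following relations, all of degree at most four.
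\begin{enumerate}
\item The $t_i$ and the $q_{ij}$ commute with every generator.
\item $\omega_{ijkl}=[X_iX_jX_k+\overline X_k\overline X_j\overline X_i,\;X_l]$ vanishes for $i<j<k<l$.
\end{enumerate}
\end{theorem}

\begin{proof}
The relations hold in $T$ because $Y+\overline Y$ is a scalar. It suffices to show that crossingless diagrams span the algebra so presented, and that they are independent in $T$.

{\em Spanning.} Repeated use of (\ref{skein}) resolves any word into diagrams. Each arc created in this way uses up two letters that were out of order in the original word. Let us resolve $\omega_{ijkl}$. Apart from terms with at most three factors $X$, it equals
\[ X_iX_jX_kX_l-X_kX_jX_iX_l-X_lX_iX_jX_k+X_lX_kX_jX_i. \]
Only the last word can produce two arcs, and the result is
\begin{equation}\label{smooth}
q_{ik}q_{jl}=q_{ij}q_{kl}+q_{il}q_{jk}+\omega',
\end{equation}
where $\omega'$ is a combination of diagrams that use each of $i,j,k,l$ once and have at most one arc.

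Suppose that a diagram contains this crossing. Factor its word $X^\alpha$ as $uv$, where the indices in $u$ are at most $j$ and those in $v$ exceed $j$. Insert the right side of (\ref{smooth}) between $u$ and $v$ and resolve. The first term lowers the total length of the arcs. The second preserves it and raises the sum of the squares of the lengths.

We claim that every diagram arising from $\omega'$ has lower total length. Give each $s\in\{i,j,k,l\}$ the allowance $|s-j|$. The allowances add up to $(k-i)+(l-j)$, the length of the two arcs removed. An arc present in $\omega'$ is no longer than the sum of the allowances of its ends, and is strictly shorter if it is $q_{kl}$. A new arc joins the inserted $X_i$ to a letter of $u$, or the inserted $X_k$ or $X_l$ to a letter of $v$. In the first case its length is at most the allowance of $i$. In the others it is strictly less than the allowance of $k$ or $l$. So the allowances are never exhausted, proving the claim. There are finitely many diagrams in each multidegree, and therefore the resolution terminates in crossingless diagrams.

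{\em Independence.} Use $a_i,t_i,b_i,c_i$ as variables in $\cO_\kk$, with weights $0$, $0$, $2i$ and $-2i-1$. Then $b_ic_j$ has negative weight if $i\le j$ and positive weight if $i>j$. It follows that the part of top weight in the upper left entry of $X^\alpha$ is $a^\alpha$, and that the part of top weight in
\[ q_{ij}=a_id_j+a_jd_i-b_ic_j-b_jc_i \]
is $-c_ib_j$. Thus the upper left entry of a diagram has top part
\[ \pm\, a^\alpha t^\beta\prod_{i<j}(c_ib_j)^{\gamma_{ij}}. \]
This monomial records $\alpha$, $\beta$, and the multisets of left and right ends of the arcs. These data determine a crossingless diagram. Indeed, if $i$ is the last left end and $j$ is the first right end after it, then $q_{ij}$ must occur, and we may remove it and repeat. So distinct crossingless diagrams have distinct top monomials, and are independent.
\end{proof}

Let $P$ be the free $T$-bimodule with one generator for each short triple commutator. By Lemma \ref{short} it maps onto $I$. Let $L$ be the kernel.

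\begin{prop}\label{presentation}
The bimodule $L$ is generated in bounded degree.
\end{prop}

\begin{proof}
If $g\in T$ is a short triple commutator then $\tr(g)=0$, so (\ref{traceless}) gives
\[ gX_i=(t_i-X_i)g+\tr(X_ig). \]
The last term is central and lies in $I$. Hence the elements $g$ and $\tr(X_ig)$ generate $I$ as a left ideal, and $I/T_+I$ vanishes in degrees above five.

Regard $\kk=T/T_+$ as a right $T$-module. Since $P$ is free as a left module, we have an exact sequence of right $T$-modules
\[ 0\rightarrow\Tor_1^T(\kk,I)\rightarrow L/T_+L\rightarrow P/T_+P\rightarrow I/T_+I\rightarrow 0. \]
The kernel of $P/T_+P\rightarrow I/T_+I$ contains everything of degree at least six, so it is generated in degrees at most six.

Next, $\Tor_1^T(\kk,I)\cong\Tor_2^T(\kk,T/I)$. Let $\cV$ and $\cW$ be the free $\kk$-modules on the generators and the relations of Theorem \ref{basis}. As for any presentation of a graded algebra, there is an exact sequence of right modules
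\[ \cW\otimes T\rightarrow \cV\otimes T\rightarrow T\rightarrow\kk\rightarrow0. \]
The first map sends a relation, written as $\sum_v v\,r_v$ according to first letters, to $\sum_v v\otimes r_v$. Therefore $\Tor_2^T(\kk,T/I)$ is a quotient, as a right module, of
\[ \ker\bigl(\cW\otimes T/I\rightarrow \cV\otimes T/I\bigr). \]
This kernel is multigraded and $\Inc$-stable. The relations fall into finitely many families of symbols, according to the relative order of their indices. By Lemma \ref{noeth} the kernel is generated in bounded degree.

Thus $L/T_+L$ is generated in bounded degree as a right module. By induction on degree, homogeneous lifts of its generators generate $L$ as a bimodule.
\end{proof}

In characteristic two we can determine $T/I$ and make the bound explicit.

\begin{lemma}\label{congruences}
Let $\kk$ be a field of characteristic two and let $U,V,Y,Z\in R$. Modulo $I$,
\[ \tr(U)[Y,Z]\equiv\tr(U[Y,Z])\quad\text{and}\quad [U,V][Y,Z]\equiv\tr(U)\tr(V)[Y,Z]. \]
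In particular $\tr(U)[Y,Z]$ is alternating in $U$, $Y$, $Z$ modulo $I$.
\end{lemma}

\begin{proof}
The first congruence is (\ref{traceless}), since $U\circ[Y,Z]=[Y,Z,U]$. Its right side is alternating. Using this twice,
\[ \tr(UV)[Y,Z]\equiv\tr(Y)\bigl([Z,U]V+U[Z,V]\bigr)\equiv\bigl(\tr(U)V+\tr(V)U\bigr)[Y,Z]. \]
Now write (\ref{CH}) for $U$ and $V$ and multiply it by $[Y,Z]$.
\end{proof}

\begin{prop}\label{eight}
If $\kk$ is a field of characteristic two, then $L$ is generated in degrees at most eight, and $\cM\subset\cI$.
\end{prop}

\begin{proof}
Let $\cU$ be the algebra defined by the relations in part (1) of Theorem \ref{basis} alone. It is the enveloping algebra of the Lie algebra over $\kk[t_1,t_2,\ldots]$ with basis $X_i$, $q_{ij}$, in which the $q_{ij}$ are central and $[X_i,X_j]=t_iX_j+t_jX_i+q_{ij}$. (Each term of the Jacobi sum occurs twice.) We use instead the basis consisting of the $X_i$ and the $e_{ij}=[X_i,X_j]$ with $i<j$. Ordered monomials in the $t_i$, $X_i$ and $e_{ij}$ are then a basis of $\cU$.

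Give $t_i$, $X_i$ and $e_{ij}$ the weights $0$, $2$ and $3$. Order monomials by degree, then by weight, and then lexicographically, comparing first the exponents of the $t_i$ from the largest index down. Every bracket of basis elements is a combination of the $e_{ij}$ over $\kk[t_1,t_2,\ldots]$, so it has lower weight than their product. Hence leading monomials multiply as in a commutative polynomial ring.

Let $J$ be the kernel of $\cU\rightarrow T/I$. Lemma \ref{congruences} provides elements of $J$ with leading monomials
\begin{equation}\label{leading}
e_{ij}e_{kl},\qquad t_ke_{ij}\ \ (k\ge i),\qquad t_k^2e_{ij}.
\end{equation}
The monomials divisible by none of these are $X^\alpha t^\beta$ and $X^\alpha t_Se_{ij}$, where $S$ is a set of indices less than $i$ and $t_S=\prod_{s\in S}t_s$. We claim that they are independent in $T/I$.

Let $\Omega$ be the algebra generated by elements $X_i$ and central elements $t_i$, subject to $t_i^2=0$ and $[X_i,X_j]=t_it_j$. By the Poincar\'e--Birkhoff--Witt theorem it has the basis $X^\alpha t_S$. It carries a derivation $\partial$ with $\partial X_i=t_i$, $\partial t_i=0$ and $\partial^2=0$. Comparing derivations on generators gives $[X_i,z]=t_i\,\partial z$. So $\partial z$ is central, and a second comparison gives $[y,z]=\partial y\,\partial z$. It follows that $\overline y=y+\partial y$ is an anti-automorphism for which $y+\overline y$ is central. Thus the relations of Theorem \ref{basis} hold in $\Omega$, and since commutators are central we obtain a homomorphism $T/I\rightarrow\Omega$. There is also a homomorphism from $T/I$ to the commutative polynomial ring in the $X_i$ and $t_i$. The latter kills the monomials $X^\alpha t_Se_{ij}$ and keeps the $X^\alpha t^\beta$ independent. The former keeps the $X^\alpha t_Se_{ij}$ independent. This proves the claim.

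The elements with leading monomials (\ref{leading}) are therefore a Gr\"obner basis of $J$ as a left ideal. In an enveloping algebra, as in a polynomial ring, the relations among the members of a Gr\"obner basis are generated by those arising from least common multiples of pairs of leading monomials \cite{KW}. (Only finitely many variables occur in any multidegree.) These relations have degree at most eight. To present $J$ as a bimodule, add relations of degree at most five that express the right multiples of its generators by $X_i$ and $t_i$ as left combinations. To pass from $J$ to $I$, add the $\omega_{ijkl}$. Finally, changing the generators to the short triple commutators requires only relations of degree at most four. This gives the bound on $L$.

As seen in Lemma \ref{noeth}, $F/\cI$ is spanned by the products $x^\alpha[x_{i_1},x_{i_2}]\cdots[x_{i_{2r-1}},x_{i_{2r}}]$ with $i_1<\cdots<i_{2r}$. Their images in $\Omega$ are independent, so the kernel of $F\rightarrow T\rightarrow\Omega$ is $\cI$. Hence $\cM\subset\cI$.
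\end{proof}

\section{The Ring of Generic Matrices}

We must now remove the traces from the presentation of $I$. Formula (\ref{absorb}) cannot simply be applied to elements of $\cI$, because its result depends on how an element is written. We work instead with formal expressions.

Let $Q$ be the free $F$-bimodule on symbols $\langle y,z,w\rangle$ and $\langle u;y,z,w\rangle$ whose entries are nonempty words. Extend the symbols multilinearly to entries in $F_+$. The degree of a symbol is the sum of the degrees of its entries, and substitutions act on $Q$ through both coefficients and entries. Define a bimodule map $\Psi:Q\rightarrow F$ by
\[ \Psi\langle y,z,w\rangle=[y,z,w],\qquad \Psi\langle u;y,z,w\rangle=[u\circ[y,z],w]. \]
For $u\in F_+$ define a bimodule endomorphism $\tau_u$ of $Q$ by
\begin{align*}
\tau_u\langle y,z,w\rangle&=\langle u;y,z,w\rangle,\\
\tau_u\langle v;y,z,w\rangle&=\langle uv;y,z,w\rangle+u\langle v;y,z,w\rangle+v\langle u;y,z,w\rangle-(u\circ v)\langle y,z,w\rangle.
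\end{align*}
Any substitution $\varphi$ commutes with $\Psi$ and satisfies $\varphi\tau_u=\tau_{\varphi(u)}\varphi$. By (\ref{CH}) and (\ref{absorb}),
\begin{equation}\label{tau}
\Phi\Psi(\tau_up)=\tr(\Phi(u))\,\Phi\Psi(p)\qquad\text{for all }p\in Q.
\end{equation}
It follows that the image of $\Phi\Psi$ is $I$. In particular, $I\subset R$.

Let $\cK=\ker\Phi\Psi$. It is a graded sub-bimodule, stable under substitutions and under every $\tau_u$. Let $\cK_N$ be the sub-bimodule generated by the substitution instances of elements of $\cK$ of degree at most $N$. By construction,
\[ \Psi(\cK_N)\subset\cM_N. \]
An {\em operator identity} is a homogeneous linear combination of composites of left multiplications and operators $\tau_u$ that becomes zero in $T$ when multiplication by $u$ is read as $\Phi(u)$ and $\tau_u$ as $\tr(\Phi(u))$. We also admit right multiplications in place of left ones, with products read in the opposite order.

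\begin{lemma}\label{operator}
Every substitution instance of an operator identity of degree $n$ maps $Q$ into $\cK_{n+5}$.
\end{lemma}

\begin{proof}
Let $\theta$ be the identity and $\theta'$ an instance. By symmetry we may assume that $\theta$ involves left multiplications, so that $\theta'$ commutes with right multiplication. It is then enough to apply $\theta'$ to $a\sigma$, where $a$ is a word and $\sigma$ a symbol. Let $\sigma_0$ be a symbol of the same kind whose entries are distinct new variables, and let $x$ be another new variable. Then $\theta'(a\sigma)$ is an instance of $\theta(x\sigma_0)$, or of $\theta(\sigma_0)$ if $a$ is empty. These elements lie in $\cK$ by (\ref{tau}), and have degree at most $n+5$.
\end{proof}

Let $\widehat\cK_N$ be the span of all $\tau_{u_1}\cdots\tau_{u_r}p$ with $r\ge0$ and $p\in\cK_N$. The next lemma says that any number of traces can be introduced at the cost of one variable.

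\begin{lemma}\label{onetrace}
If $N\ge6$ then $\widehat\cK_N\subset\cK_{N+1}$.
\end{lemma}

\begin{proof}
Let $p_0\in\cK$ have degree at most $N$, and let $x$ be a variable not occurring in it. For any substitution $\varphi$, the element $\tau_u\varphi(p_0)$ is an instance of $\tau_xp_0\in\cK$. Since $\tau_u$ is a bimodule map, $\tau_u\cK_N\subset\cK_{N+1}$. This settles $r\le1$. By (\ref{CH}),
\begin{equation}\label{twotraces}
\tau_u\tau_v-\tau_{uv}-u\tau_v-v\tau_u+u\circ v
\end{equation}
is an instance of an operator identity of degree two, so it maps $Q$ into $\cK_7\subset\cK_{N+1}$. Apply it, with $u=u_1$ and $v=u_2$, to $\tau_{u_3}\cdots\tau_{u_r}p$. The lemma follows by induction on $r$.
\end{proof}

\begin{prop}\label{kernel}
If $N\ge9$ and $L$ is generated in degrees at most $N$, then $\cK=\cK_{N+1}$.
\end{prop}

\begin{proof}
Put $Q'=Q/\widehat\cK_N$. Let $X_i$ act on either side of $Q'$ as multiplication by $x_i$, and let $t_i$ act on either side as $\tau_{x_i}$. The relations of Theorem \ref{basis} give operator identities of degree at most four. By Lemma \ref{operator} they hold on $Q'$, which is thus a $T$-bimodule. Sending each short triple commutator to its symbol defines a bimodule map $P\rightarrow Q'$, and the composition
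\[ P\longrightarrow Q'\stackrel{\Phi\Psi}{\longrightarrow}I \]
is the map with kernel $L$.

We claim that $P\rightarrow Q'$ is onto. Written with symbols, the three relations of Lemma \ref{short} are elements of $\cK$ of degree at most five. So the image of $P$ contains every $\langle y,z,w\rangle$. The operator (\ref{twotraces}) vanishes on $Q'$, and induction on the length of $u$ shows that the image is stable under every $\tau_u$. Hence it contains every $\langle u;y,z,w\rangle$ as well.

A homogeneous element of $L$ of degree at most $N$ maps to the class of an element of $\cK$ of the same degree, and so to zero. Thus all of $L$ maps to zero, and $Q'\rightarrow I$ is injective. This means that $\cK=\widehat\cK_N$, and Lemma \ref{onetrace} completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $\kk$ be a commutative Noetherian ring and $\cM$ the ideal of identities of the generic $2\times2$ matrices over $\kk$.
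\begin{enumerate}
\item $\cM$ is finitely generated as a T-ideal.
\item If $K$ is an infinite field of characteristic two, then every identity of $M_2(K)$ follows from those of degree at most ten.
\item The $K$-algebra $M_2(K)$ has a finite basis of identities for every field $K$. The ring $M_2(K)$ has a finite basis of identities for every integral domain $K$, in particular for $K=\bZ$.
\end{enumerate}
\end{theorem}

\begin{proof}\mbox{}
\begin{enumerate}
\item By Lemma \ref{noeth}, the image of $\cM$ in $F/\cI$ is generated in bounded degree. Choose $N\ge9$ so large that $\cM\subset\cM_N+\cI$ and, using Proposition \ref{presentation}, that $L$ is generated in degrees at most $N$. Then $\cM=\cM_N+(\cM\cap\cI)$. An element of $\cM\cap\cI$ has the form $\Psi(p)$, and necessarily $p\in\cK$. By Proposition \ref{kernel} it lies in $\Psi(\cK_{N+1})\subset\cM_{N+1}$. So $\cM=\cM_{N+1}$.
\item Take $\kk=K$. By Proposition \ref{eight} the preceding argument works with $N=9$.
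\item For infinite $K$ apply part (1), taking $\kk=K$ in the first statement and the prime subring of $K$ in the second. In characteristic $p$ the ring identity $px=0$ must be added. For finite $K$ the statements are those of \cite{MK}, \cite{kruse} and \cite{lvov}.
\end{enumerate}
\end{proof}

We turn to the application. From now on $\kk$ is an infinite field of characteristic two. A polynomial $f$ is {\em central} if $\Phi(f)$ is a scalar, or equivalently if all values of $f$ on $M_2(\kk)$ are scalars. The central polynomials form a {\em T-space}, meaning a linear subspace stable under substitutions. In view of Theorem \ref{main} one might expect it to be finitely generated. To see that it is not, we need the following description of the scalars in question \cite{donkin}.

\begin{theorem}\label{donkin} {\rm (Donkin)}
Let $C\subset\cO_\bZ$ be the ring generated by the $\det X_i$ and the traces of words in the $X_i$. The natural map $C\otimes\kk\rightarrow\cO_\kk$ is injective, and its image is the ring of invariants under simultaneous conjugation.
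\end{theorem}

The loop count below is the $\mathfrak{gl}_2$ weight system of knot theory \cite{BN}. The use of long products of squares goes back to Grishin \cite{grishin}, and the contraction in Case 2 to Razmyslov \cite{razbook}.

\begin{theorem}\label{central} {\rm (Compare \cite{BR} and \cite{BKKS} for Grassmann algebras).}
The T-space of central polynomials of $M_2(\kk)$ is not finitely generated, even if substitutions with constant terms are permitted.
\end{theorem}

\begin{proof}
For $m\ge2$ set $U=X_1X_2X_3^2\cdots X_m^2$ and
\[ \rho_m=\tr([X_1,X_2]U). \]
We first show that $\rho_m\in R$, so that it is the image of a central polynomial. In characteristic two $[Y,X_i^2]=[Y,X_i,X_i]$, so squares are central modulo $I$. Using Lemma \ref{congruences} twice,
\[ \rho_m\equiv t_1[X_2,U]\equiv t_1[X_2,X_1]X_2X_3^2\cdots X_m^2\equiv0\pmod I. \]
Hence $\rho_m\in I\subset R$.

Next we construct a functional on the invariants of degree two in each of $X_1,\ldots,X_m$ and degree zero in the other matrices. For $S\subset\{1,\ldots,m\}$ define a linear map $\bE_S$ from this component of $\cO_\bZ$ to $\bZ$, one index at a time. If $i\notin S$, replace $X_i$ by the identity matrix. If $i\in S$, replace the product of entries $(X_i)_{ab}(X_i)_{cd}$ by $\delta_{ad}\delta_{bc}$. In other words, $X_i\otimes X_i$ is replaced by the identity or by the flip of $\bZ^2\otimes\bZ^2$.

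This sends $\det X_i$ to $1$ if $i\notin S$ and to $-1$ if $i\in S$. A product of traces of nonempty words is described by a permutation $\pi$ of the positions of its letters, with one cycle for each word. Its value is $2^c$, where $c$ is the number of cycles of $\pi\sigma_S$, and $\sigma_S$ exchanges the two positions of $X_i$ for each $i\in S$. Put
\[ \bE=\sum_{|S|\ {\rm even}}\bE_S. \]
Then $\bE$ is even on every product of generators of $C$ that contains a trace, and it equals $2^{m-1}$ on $\prod\det X_i$. By Theorem \ref{donkin}, $\frac12\bE$ induces a $\kk$-linear functional $\kappa$ on the invariants of our multidegree.

We claim that $\kappa(\rho_m)=1$. The value $\bE_S(\rho_m)$ vanishes unless $S$ contains $1$ and $2$. In that case $\tr([X_1,X_2]X_1X_2)$ contributes $2-8$, and each $X_i^2$ with $i\in S$, $i\geq 3$, contributes a factor of $2$. Therefore
\[ \bE(\rho_m)=-6\sum_{\substack{S'\subset\{3,\ldots,m\}\\ |S'|\ {\rm even}}}2^{|S'|}\equiv2\pmod4. \]

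Now suppose that the central polynomials of degree at most $n$ generate the T-space, and take $m=n+2$. Expand the substitutions multilinearly. Multihomogeneous components of central polynomials are central, and so is the result of setting a variable equal to $1$. Thus $\rho_m$ is a linear combination of elements $f(W_1,\ldots,W_r)$ of its own multidegree, where $f$ is a multihomogeneous central polynomial of degree at most $n$ and the $W_j$ are nonempty words in the $X_i$. Each variable of $f$ has degree one or two. We obtain a contradiction by showing that $\kappa$ kills every such element.

{\em Case 1: Every variable has degree two.} Then the words $W_j$ together contain each $X_i$ exactly once. Under $\bE_S$ the tensor $W_j\otimes W_j$ becomes the identity or the flip, according to the parity of the number of letters of $W_j$ indexed by $S$. Each list of $r$ parities arises from exactly $2^{m-r}$ sets $S$, and it determines the parity of $|S|$. So $\bE(h(W_1,\ldots,W_r))$ is divisible by $2^{m-r}$, hence by four, for every $h\in C$ of the same multidegree as $f$. By Theorem \ref{donkin}, $\Phi(f)$ is a $\kk$-linear combination of such elements $h$.

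{\em Case 2: Some variable, say $x_1$, has degree one.} Write $\Phi(f)=\sum_s\lambda_sA_sX_1B_s$, where $A_s$ and $B_s$ are words in the other matrices. This is a scalar depending linearly on $X_1$, so it equals $\tr(X_1Y)$ for some matrix $Y$ not involving $X_1$. Substitute the matrix unit $E_{ba}$ for $X_1$, multiply on the left by $E_{ab}$, and sum over $a$ and $b$. The result is $Y=\sum_s\lambda_s\tr(A_s)B_s$, whence
\[ \Phi(f)=\sum_s\lambda_s\tr(A_s)\tr(X_1B_s). \]
Terms in which $A_s$ is empty vanish, since $\tr(1)=0$. So $f(W_1,\ldots,W_r)$ is a combination of products of exactly two traces of nonempty words. For such a product $\pi$ has two cycles. If $|S|$ is even, then $\pi\sigma_S$ has the same sign as $\pi$, and hence a positive even number of cycles. Again $\bE$ is divisible by four.
\end{proof}

\end{document}
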